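\documentclass[12pt]{amsart}

\usepackage{amsmath, amsfonts, amssymb, mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cyl}{\mathscr{Z}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Compact Oka surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We determine which compact complex surfaces are Oka. They are precisely the surfaces that are dominable by $\C^2$, and we list them. It follows that the Oka property is a bimeromorphic invariant of compact surfaces, that a compact K\"ahler surface is Oka if and only if it is special in the sense of Campana, and that the Oka fibres in a family of compact surfaces form an open set. The main step is to show that the complement of a finite set in an arbitrary K3 surface is Oka.
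\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent
A complex manifold $Y$ is Oka if every holomorphic map to $Y$ from a neighbourhood of a compact convex set $K\subset\C^k$, $k\geq1$, is a uniform limit on $K$ of holomorphic maps $\C^k\to Y$. For background, see the monograph \cite{Forstneric-book}. A basic problem is to locate the Oka manifolds in the Enriques--Kodaira classification of compact complex surfaces. It motivated L\'arusson's work on deformations \cite{Larusson}, where the Oka fibres in a family of compact manifolds were shown to form a $G_\delta$ set. In this paper we solve the problem.

A good deal is already known. Buzzard and Lu \cite{Buzzard-Lu} determined which projective surfaces are dominable, that is, admit a holomorphic map from $\C^2$ of rank 2 at some point, apart from those birational to a K3 surface that is neither elliptic nor Kummer. Forstneri\v c and L\'arusson \cite{Forstneric-Larusson} treated the known minimal surfaces of class VII and showed that the set of Oka fibres need not be closed. In 2026, Xie and Zhao \cite{Xie-Zhao} showed that Oka K3 surfaces are dense in moduli, and OpenAI \cite{OpenAI-K3} proved that every K3 surface is Oka, settling the problem for \emph{minimal} surfaces of Kodaira dimension zero and, with \cite{OpenAI-GSS}, of class VII. An, Du, Guo, Wang, and Xie \cite{ADGWX} then developed the analytic part of \cite{OpenAI-K3} into a local characterisation of Oka manifolds.

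With that characterisation, fibred surfaces and their blow-ups can be handled by the method of Buzzard and Lu. The difficulty lies with the blow-ups of non-projective K3 surfaces, which to our knowledge have remained open. A general K3 surface has no curves and no nontrivial automorphisms. Its being Oka is of no direct help: one has no control over the preimage of a point by an entire map, and discrete subsets of $\C^2$ can be unavoidable \cite{Rosay-Rudin}.

We prove that the complement of a finite set in any K3 surface is Oka (Theorem \ref{t:K3}). This leads to our main result (Theorem \ref{t:main}). \emph{A compact complex surface is Oka if and only if it is dominable, if and only if its minimal models are rational, ruled over an elliptic curve, Hopf, Enoki, of Kodaira dimension zero, or properly elliptic over a non-hyperbolic orbifold. It then remains Oka when any finite set is removed.} Hence the Oka property is a bimeromorphic invariant of compact surfaces (Corollary \ref{c:bimeromorphic}). A compact K\"ahler surface is Oka if and only if it is not of general type and its fundamental group is virtually abelian (Corollary \ref{c:group}). For families of surfaces, L\'arusson's $G_\delta$ set is open, and outside class VII it is also closed (Theorem \ref{t:open}).

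The proof of Theorem \ref{t:K3} is a deformation argument. Two of its ideas come from earlier work: the use of Verbitsky's description of orbit closures in the period domain, as in \cite{KLV, Xie-Zhao, OpenAI-K3}, and the construction of families of entire curves by sewing annuli along symplectic transition maps, as in \cite{OpenAI-K3}. What is new is where the annuli lie and how they are selected. They follow an infinite path through six rational curves on a smooth K3 surface $X_0$. When $X_0$ is deformed, each circuit of the path displaces the annuli by a period of the symplectic form, and we choose the path so that the displacements cancel. The resulting entire curves stay close to the six curves and miss a prescribed finite set. Every K3 surface of Picard number less than 20 occurs among the deformations to which this applies, arbitrarily close to a suitable $X_0$.

Three results are quoted from recent preprints. Two are the local Theorems \ref{t:local} and \ref{t:extension} below. The third is the global spherical shell theorem \cite{OpenAI-GSS}. It serves only to show that the list of surfaces of class VII is complete, and it plays no part in proving that any surface is Oka. We do not use the theorem that K3 surfaces are Oka.

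\section{The local approximation property}

\noindent
A \emph{surface} is a connected complex manifold of dimension 2. We write $\Delta_r=\{z\in\C:|z|<r\}$ and $\Delta=\Delta_1$. A \emph{disc} in a surface $Y$ is a holomorphic map $f$ from a neighbourhood of $\bar\Delta$ to $Y$, and its \emph{boundary} is $f(\partial\Delta)$. A \emph{Zariski open} set is the complement of a closed analytic subset.

\begin{definition}[\cite{ADGWX}, Def.\ 1.2]
\label{d:LAP}
A surface $Y$ has the \emph{local approximation property} at $y$ if there are a neighbourhood $V$ of $y$, numbers $\tau>0$ and $R_\nu\to\infty$, and holomorphic maps $h_{j,\nu}:V\times\Delta_{R_\nu}\to Y$, $j=1,2$, with $h_{j,\nu}(\cdot,0)=\id_V$, which converge locally uniformly on $V\times\Delta_\tau$ to maps $h_j$ such that $\partial_th_1(y,0)$ and $\partial_th_2(y,0)$ are linearly independent. The open set of such points $y$ is denoted $G(Y)$.
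\end{definition}

\begin{theorem}[\cite{ADGWX}, Thms.\ 1.3 and 1.9]
\label{t:local}
A surface $Y$ is Oka if $G(Y)$ contains a nonempty Zariski open set. In particular, $Y$ is Oka if it has a nonempty Zariski open subset that is Oka.
\end{theorem}

A \emph{strip through} $y$ is a holomorphic map $s:\C\times\Delta_b\to Y$, together with a point of $s^{-1}(y)$ at which $s$ is locally biholomorphic. Its \emph{direction} is the derivative of $s$ at that point with respect to the first variable. If there are two strips through $y$ with independent directions, then $y\in G(Y)$, as we see from the maps $(x,t)\mapsto s(s^{-1}(x)+(t,0))$. In particular, $y\in G(Y)$ if $Y$ is \emph{dominable at} $y$, meaning that some holomorphic map $\C^2\to Y$ is locally biholomorphic at a preimage of $y$.

\begin{theorem}[\cite{OpenAI-K3}, Prop.\ 2.9]
\label{t:extension}
Let $F$ be a holomorphic map from a neighbourhood of $\bar\Delta\times\{0\}$ in $\C^2$ to a surface $Y$, with $F(\partial\Delta\times\{0\})\subset G(Y)$. Then there are $b>0$ and holomorphic maps $F_\nu:\Delta_\nu\times\Delta_b\to Y$, $\nu=2,3,\ldots$, converging to $F$ uniformly on $\Delta\times\Delta_b$.
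\end{theorem}

In \cite{OpenAI-K3}, the hypothesis is that each of the sets $F(\{\zeta\}\times\bar\Delta_{2b})$, $\zeta\in\partial\Delta$, lies in a coordinate neighbourhood witnessing a local property called $L$. By the appendix of \cite{ADGWX}, $L$ holds exactly at the points of $G(Y)$. By compactness, the hypothesis is therefore satisfied for small $b$.

Every disc $f$ in $Y$ has a \emph{thickening}: a holomorphic map $\Phi(z,v)$ from a neighbourhood of $\bar\Delta\times\{0\}$ in $\C\times\C^2$ to $Y$, with $\Phi(\cdot,0)=f$ and $\partial_v\Phi$ invertible. This is a standard consequence of the existence of a Stein neighbourhood of the graph of $f$ (see \cite{OpenAI-K3}, Lemma 2.6). For small affine discs, the next lemma is \cite{OpenAI-K3}, Cor.\ 2.10, and the argument is the same.

\begin{lemma}
\label{l:disc}
A disc in $Y$ whose boundary lies in $G(Y)$ takes $\bar\Delta$ into $G(Y)$.
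\end{lemma}

\begin{proof}
Call the disc $f$. After a M\"obius transformation, it suffices to show that $f(0)\in G(Y)$. Let $\Phi$ be a thickening of $f$. For small $a\in\C^2$, the disc $z\mapsto\Phi(z,za)$ has its boundary in $G(Y)$. At $0$ it has value $f(0)$ and derivative $f'(0)+\partial_v\Phi(0,0)a$. Choose $a_1,a_2$ for which the derivatives are independent. Then choose $e_1,e_2\in\C^2$ such that $F_j(z,u)=\Phi(z,za_j+ue_j)$ is locally biholomorphic at the origin. Let $F_{j,\nu}\to F_j$ be given by Theorem \ref{t:extension}. For large $\nu$, these maps have local inverses on a fixed neighbourhood of $f(0)$, converging to that of $F_j$. The maps $h_{j,\nu}(x,t)=F_{j,\nu}(F_{j,\nu}^{-1}(x)+(t,0))$, $|t|<\nu-1$, are as in Definition \ref{d:LAP}.
\end{proof}

\section{Fibred surfaces}

\begin{definition}
A surface $Y$ is \emph{Oka with punctures} if $Y\setminus P$ is Oka for every finite, possibly empty, set $P\subset Y$.
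\end{definition}

\begin{lemma}
\label{l:permanence}
A surface is Oka with punctures if it has a nonempty Zariski open subset with this property, if it is the blow-up at a point of a surface with this property, or if it has a finite unbranched cover with this property.
\end{lemma}

\begin{proof}
The first statement follows from Theorem \ref{t:local}, and the second from the first. The third holds because the Oka property descends through covering maps (\cite{Forstneric-book}, \S5.6).
\end{proof}

Consider a relatively minimal elliptic fibration over a compact Riemann surface of genus $g$, with multiple fibres of multiplicities $m_1,\ldots,m_k$. Its base orbifold is \emph{hyperbolic} if $2g-2+\sum(1-1/m_i)>0$. The following result adapts the construction of dominating maps in \cite{Buzzard-Lu}. For torus fibrations with a section, see also \cite{ADGWX2}.

\begin{proposition}
\label{p:fibred}
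Let $\pi:Y\to R$ be a holomorphic map from a surface onto a compact Riemann surface. Suppose that $\pi$ is a fibre bundle with fibre $\C$ or $\PP^1$ and $R$ has genus at most $1$, or that $\pi$ is a proper, relatively minimal elliptic fibration whose base orbifold is not hyperbolic. Then $Y$ is Oka with punctures.
\end{proposition}

We use Forstneri\v c's Oka principle for branched maps (\cite{Forstneric-branched}, Thm.\ 2.1; \cite{Forstneric-book}, \S6.14). Let $W\to M$ be a holomorphic map from a complex space onto a Stein manifold. Suppose that outside a closed analytic set $M_0\subset M$ it is a submersion which, locally over $M\setminus M_0$, has dominating fibre sprays. Then for every continuous section that is holomorphic near $M_0$, there is a holomorphic section agreeing with it to first order along $M_0$. Bundles with fibre $\C$ or $\PP^1$ have such sprays, and so do smooth families of tori (\cite{Larusson}, proof of Thm.\ 16).

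\begin{proof}[Proof of Proposition \ref{p:fibred}]
Define $\varphi:\C\to R$ as follows. If $R=\PP^1$ and there are at most two multiple fibres, place them over $0$ and $\infty$ and let $\varphi=\exp$. Otherwise the orbifold universal cover of $R$ is $\C$ or $\PP^1$, and we let $\varphi$ be the covering map, restricted to $\C$. Let $P\subset Y$ be finite. Let $\Sigma\subset R$ be a finite set containing $\pi(P)$, the critical values of $\pi$ and $\varphi$, and the values omitted by $\varphi$. Let $T=\varphi^{-1}(\Sigma)$.

By Kodaira's list of singular fibres, for each $s\in T$, the fibre over $\varphi(s)$ has a component whose multiplicity $m$ divides the local degree of $\varphi$ at $s$. At a general point of this component, $\pi$ has the local form $(x,y)\mapsto x^m$. Hence, near $s$, $\varphi$ has a holomorphic lifting by $\pi$ that avoids $P$.

Take $y_0\in Y\setminus\pi^{-1}(\Sigma)$ and $s_0\in\varphi^{-1}(\pi(y_0))$. There are local coordinates $(s,u)$ near $y_0=(s_0,0)$ in which $\pi(s,u)=\varphi(s)$. Near $s_0$, lift $\varphi$ by $s\mapsto(s,0)$. We now have liftings on a locally finite family of disjoint closed discs about the points of $T\cup\{s_0\}$. They extend to a continuous lifting $\sigma:\C\to Y$. Indeed, away from the discs, $\varphi^*Y$ is a fibre bundle with connected fibres, and $\C$ deformation retracts onto the union of the discs and a graph.

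Using a cut-off function, modify the map $(s,u)\mapsto\sigma(s)$ in a small neighbourhood of $(s_0,0)$, through liftings of $(s,u)\mapsto\varphi(s)$, so that near $(s_0,0)$ it is the identity in our coordinates. Apply the Oka principle to the pullback of $Y$ to $M=\C^2$, with $M_0=(T\times\C)\cup\{(s_0,0)\}$. We obtain a holomorphic map $F:\C^2\to Y$ with $\pi F(s,u)=\varphi(s)$, which is locally biholomorphic at $(s_0,0)$, takes this point to $y_0$, and satisfies $F(s,u)=\sigma(s)$ for $s\in T$. Thus $F$ avoids $P$. So $Y\setminus P$ is dominable at every point outside $\pi^{-1}(\Sigma)$, and Theorem \ref{t:local} applies.
\end{proof}

\section{Chains of annuli}

\noindent
Let $\cyl=\C/2\pi i\Z$ and $\cyl(a,b)=\{\theta\in\cyl:a<\Re\theta<b\}$. We use coordinates $(\theta,J)$ on $\cyl\times\C$ and the maximum norm on $\C^2$. Let $O=\cyl(-4,4)\times\Delta_{1/2}$, and let $\gamma$ be the circle $\{\Re\theta=0,\ J=0\}$, oriented by the imaginary part of $\theta$.

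\begin{definition}
\label{d:chain}
Let $0<\eta<1/2$. An \emph{$\eta$-chain} in a surface $Y$ consists of the following data for each $k\in\Z$: a number $L_k\in\C$ with $\ell_k=\Re L_k\geq2$, a holomorphic map
\[ \phi_k:Q_k=\cyl(-5,\ell_k+5)\times\Delta\to Y, \]
a holomorphic function $g_k$ on $Q_k$, and a holomorphic map $E_k:O\to\C^2$. Writing
\[ S_k(\theta,J)=(\theta+L_k,J),\qquad T_k=\id+E_k,\qquad \lambda_k=(J+g_k)\,d\theta, \]
we require that
\begin{enumerate}
\item $|g_k|\leq\eta$ and $|E_k|\leq\eta$,
\item $\phi_k\circ S_k=\phi_{k+1}\circ T_k$ on $O$,
\item the form $T_k^*\lambda_{k+1}-S_k^*\lambda_k$ is closed, and the numbers
\[ c_k=\frac1{2\pi i}\int_\gamma\big(T_k^*\lambda_{k+1}-S_k^*\lambda_k\big) \]
satisfy $|c_j+\cdots+c_k|\leq\eta$ whenever $j\leq k$.
\end{enumerate}
\end{definition}

The next result is a relative of the sewing theorem of \cite{OpenAI-K3}, which is proved there by a quadratic iteration for exact transition maps. We allow nonzero periods $c_k$ with bounded sums, and we give a direct fixed point argument.

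\begin{theorem}
\label{t:chain}
There are absolute constants $\eta_0,M>0$ with the following property. For every $\eta$-chain with $\eta\leq\eta_0$, there is a holomorphic map
\[ s:\cyl\times\Delta_{1/4}\to\bigcup\phi_k(Q_k)\subset Y \]
such that on $\cyl(0,\ell_0)\times\Delta_{1/4}$ we have $s=\phi_0\circ(\id+v)$, with $v$ holomorphic and $|v|\leq M\eta$.
\end{theorem}

\begin{proof}
Let $U=\Delta_{1/4}$ and $\delta=M\eta$. The constant $M\geq1$ is chosen below, and then $\eta_0$ is taken so small that $\delta\leq1/10$ and $\delta^2\leq\eta$. Let $\mathscr K$ be the set of all sequences $(v_k,\tau_k)_{k\in\Z}$ of holomorphic maps
\[ v_k=(a_k,b_k):\cyl(-2,\ell_k+2)\times U\to\C^2,\qquad \tau_k:U\to\C, \]
bounded by $\delta$. In the product of the compact-open topologies, $\mathscr K$ is compact and convex. We usually suppress the variable $u\in U$, and write
\[ f_k(\theta)=(\theta+a_k(\theta),\,u+b_k(\theta))\in Q_k. \]
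Our aim is to find an element of $\mathscr K$ such that
\begin{equation}
\label{e:match}
f_{k+1}(\theta-\tau_k)=T_k\circ S_k^{-1}\circ f_k(\theta+L_k),\qquad\theta\in\cyl(-1,1),\ k\in\Z.
\end{equation}
Let $e_k(\theta)=E_k(S_k^{-1}f_k(\theta+L_k))$. This map is holomorphic and bounded by $\eta$ on $\cyl(-3,2)\times U$, and \eqref{e:match} says that
\begin{equation}
\label{e:cousin}
v_{k+1}(\theta-\tau_k)-v_k(\theta+L_k)=e_k(\theta)+(\tau_k,0).
\end{equation}

We define a map from $\mathscr K$ to itself. Split the Laurent series of $e_k$ in $e^\theta$ into its negative, constant, and positive parts: $e_k=e_k^-+e_k^0+e_k^+$. For an absolute constant $C$,
\[ |e_k^-|\leq C\eta\, e^{-\Re\theta}\ \text{ if }\Re\theta>-3,\qquad |e_k^+|\leq C\eta\, e^{\Re\theta}\ \text{ if }\Re\theta<2. \]
This follows from the Cauchy estimates when $\Re\theta\geq-2$ and $\Re\theta\leq1$, respectively, and on the remaining annuli from $e_k^\pm=e_k-e_k^0-e_k^\mp$. Define functions $p_k$ on $U$ by $p_0=0$ and $p_{k+1}=p_k+L_k+\tau_k$, and let
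\[ w_k(\theta)=\sum_{j<k}e_j^-(\theta+p_k-p_j-L_j)-\sum_{j\geq k}e_j^+(\theta+p_k-p_j-L_j). \]
For $\theta\in\cyl(-2,\ell_k+2)$, the real part of the argument of the $j$th term is greater than $-3+(k-j-1)$ if $j<k$, and less than $2-(j-k)$ if $j\geq k$. So the series are defined and converge geometrically, and $|w_k|\leq C_1\eta$ for an absolute constant $C_1$. Also,
\begin{equation}
\label{e:split}
w_{k+1}(\theta-\tau_k)-w_k(\theta+L_k)=e_k^-(\theta)+e_k^+(\theta).
\end{equation}

Let $\langle\cdot\rangle$ denote the mean over the circle $\Re\theta=0$, and let a prime denote $\partial/\partial\theta$. Note that $\langle w_k\rangle=0$. Define $\sigma_k$ by $\sigma_0=0$ and $\sigma_{k+1}=\sigma_k+c_k$, so that $|\sigma_k|\leq\eta$, and let
\[ m_k=\sigma_k-\big\langle b_ka_k'+(g_k\circ f_k)(1+a_k')\big\rangle. \]
This is a holomorphic function of $u$. Since $|a_k'|\leq\delta$ on $\cyl(-1,1)$, we have $|m_k|\leq3\eta+\delta^2\leq4\eta$. Let $M=C_1+4$. Then
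\[ (v_k,\tau_k)_k\longmapsto\big(w_k+(0,m_k),\ -\mathrm{pr}_1(e_k^0)\big)_k \]
maps $\mathscr K$ into itself. It is continuous, since each term depends continuously on finitely many of the unknowns and the series converge uniformly. By the Schauder--Tychonoff theorem, it has a fixed point.

At the fixed point, $\langle b_k\rangle=m_k$, so
\begin{equation}
\label{e:action}
\frac1{2\pi i}\oint f_k^*\lambda_k=\big\langle(u+b_k+g_k\circ f_k)(1+a_k')\big\rangle=u+\sigma_k.
\end{equation}
By Cauchy's theorem, the integral may be taken over any circle $\Re\theta=\mathrm{const}$ in the domain of $f_k$. By \eqref{e:split}, the first component of \eqref{e:cousin} holds, and the second holds up to a function $d_k$ of $u$ alone. Thus the left side of \eqref{e:match} is $\beta+(0,d_k)$, where $\beta$ is the right side.

We claim that $d_k=0$. Restrict to $\Re\theta=0$. By \eqref{e:action} and condition (3), the integral of $\lambda_{k+1}/2\pi i$ over the loop $\beta$ is $u+\sigma_k+c_k=u+\sigma_{k+1}$. By \eqref{e:action} again, this is also its integral over $\beta+(0,d_k)$. Subtracting gives
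\[ 0=d_k+\Big\langle\big(g_{k+1}(\beta+(0,d_k))-g_{k+1}(\beta)\big)\big(1+a_{k+1}'(\theta-\tau_k)\big)\Big\rangle. \]
Both loops lie in $\{|J|<1/2\}$, where $|\partial g_{k+1}/\partial J|\leq2\eta$. Hence $|d_k|\leq2\eta(1+\delta)|d_k|$, so $d_k=0$ and \eqref{e:match} holds.

Finally, set $s(\theta,u)=\phi_k(f_k(\theta-p_k(u),u))$ on the open set
\[ \Re p_k(u)-\tfrac12<\Re\theta<\Re p_{k+1}(u)+\tfrac12. \]
These sets cover $\cyl\times U$, and only consecutive ones meet. By \eqref{e:match} and condition (2), the definitions agree on the overlaps. Take $v=v_0$.
\end{proof}

\section{The Oka property in a family of K3 surfaces}
\label{s:family}

\noindent
In this section, $X_0$ is a K3 surface with six smooth rational curves $A$, $A'$, $C_1,\ldots,C_4$ such that
\begin{itemize}
\item[$(*)$] $A\cdot C_i=A'\cdot C_i=1$ for all $i$, all other pairs of the curves are disjoint, and their union $D$ is the support of an effective ample divisor.
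\end{itemize}
The singularities of $D$ are then nodes. It contains the three cycles
\[ F_j=C_1+A+C_j+A',\qquad j=2,3,4. \]
Let $\pi:X\to B$ be a family of K3 surfaces over a ball, with fibres $X_t$ and central fibre $X_0$. We identify the homology groups of the fibres. Let $\omega_t$ be a nowhere vanishing holomorphic 2-form on $X_t$, depending holomorphically on $t$. Note that $\int_{F_j}\omega_0=0$.

\begin{definition}
A point $t\in B$ is \emph{balanced} if $0$ lies in the convex hull of the three complex numbers $\int_{F_j}\omega_t$, $j=2,3,4$.
\end{definition}

\begin{theorem}
\label{t:balanced}
Let $t_n\to0$ be a sequence of balanced points, and let $P_n\subset X_{t_n}$ be finite sets of bounded cardinality. Then $Y_n=X_{t_n}\setminus P_n$ is Oka for all large $n$.
\end{theorem}

It suffices to prove this for a subsequence of any given subsequence. So we may assume that the sets $P_n$ accumulate only at a finite set $P_0\subset X_0$. Let $\Gamma$ be the set of points of $X_0$ that have a neighbourhood $V$ in $X$ with $V\cap Y_n\subset G(Y_n)$ for all large $n$. It is open. If $\Gamma=X_0$, then by compactness $G(Y_n)=Y_n$ for large $n$, and Theorem \ref{t:local} completes the proof.

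We will twice use the following fact (\cite{Larusson}, Lemma 11). A holomorphic map from a Stein manifold to $X_0$, restricted to a relatively compact open set, extends to a holomorphic family of maps to the nearby fibres $X_t$.

\begin{lemma}
\label{l:spread}
{\rm(a)} A disc in $X_0$ with boundary in $\Gamma$ takes $\bar\Delta$ into $\Gamma$.

{\rm(b)} If $\Gamma$ meets $D$, then $\Gamma=X_0$.
\end{lemma}

\begin{proof}
(a) Call the disc $f$. It suffices to show that $f(0)\in\Gamma$. There is a neighbourhood $V$ of $f(\partial\Delta)$ in $X$ with $V\cap Y_n\subset G(Y_n)$ for all large $n$. Extend a thickening of $f$ to a holomorphic family $\Phi(z,v,t)\in X_t$. Choose $\delta>0$ such that, for $|v|<2\delta$ and $|t|<\delta$, the derivative $\partial_v\Phi$ is invertible and $\Phi(\partial\Delta,v,t)\subset V$. The points $\Phi(0,v,t)$ with $|v|,|t|<\delta$ fill a neighbourhood of $f(0)$ in $X$. Let $y=\Phi(0,v,t_n)\in Y_n$ be such a point, with $n$ large. The map $(z,a)\mapsto\Phi(z,v+za,t_n)$, where $a\in\C^2$ and $|a|<\delta$, is a submersion where $z\neq0$. So the preimage of $P_n$ is a complex curve, and its projection to the $a$-space has measure zero. For almost every $a$, we thus get a disc in $Y_n$ through $y$ with boundary in $G(Y_n)$. By Lemma \ref{l:disc}, $y\in G(Y_n)$.

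(b) Suppose that a component of $D$ meets $\Gamma$. Removing from it a small round disc whose closure lies in $\Gamma$ leaves a disc with boundary in $\Gamma$. So the whole component lies in $\Gamma$. As $D$ is connected, $D\subset\Gamma$. Hence $K=X_0\setminus\Gamma$ is a compact subset of the affine surface $X_0\setminus D$, which we embed in some $\C^N\setminus\{0\}$ as a closed submanifold of $\C^N$. If $K$ is not empty, let $x$ be a point of $K$ of largest norm. The complex hyperplane through $x$ orthogonal to $x$ meets $K$ only in $x$, and its intersection with the surface has positive dimension at $x$. This intersection contains a small disc through $x$ whose boundary misses $x$ and therefore lies in $\Gamma$. This contradicts (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:balanced}]
We must show that $\Gamma$ meets $D$.

\smallskip
\noindent
\emph{Step 1: Coordinates along the cycles.} We traverse $F_j$ in the cyclic order $C_1,A,C_j,A'$. At each node of $D$, choose local coordinates $(x,y)$ such that we arrive along $\{y=0\}$, we leave along $\{x=0\}$, and $\omega_0=dx\wedge dy$ at the node itself. For each component $C$ of $F_j$, choose an isomorphism $z:C\to\PP^1$ taking the node where we enter $C$ to $0$ and the node where we leave $C$ to $\infty$. On $C$, near these two nodes respectively,
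\begin{equation}
\label{e:z}
z=\mu y(1+O(y)),\qquad 1/z=\nu x(1+O(x)),
\end{equation}
with constants $\mu,\nu\neq0$. The curve $C^*=z^{-1}(\C^*)$ has a Stein neighbourhood by Siu's theorem. So $z$ extends holomorphically to a neighbourhood of $C^*$, and there is a holomorphic function $I$ on this neighbourhood, vanishing on $C^*$, such that $\omega_0=dI\wedge dz/z$ at the points of $C^*$. Then $(z,I)$ is a coordinate system near each compact subset of $C^*$. Comparing the two expressions for $\omega_0$ and using \eqref{e:z}, we find that on $C^*$, near the two nodes respectively,
\begin{equation}
\label{e:I}
I/(xy)=1+O(y),\qquad I/(xy)=1+O(x).
\end{equation}
We use the same coordinates along $C_1$ for all three cycles.

Let $(z_j,I_j)$ be the coordinates along $A$ belonging to $F_j$. The restriction of $I_2/I_3$ to $A$ is $d\log z_3/d\log z_2$. It is a nonconstant rational function, because $z_2$ and $z_3$ have different poles. Fix a point $q\in A$, not a node of $D$, where its derivative is not zero. There is $\rho_0>0$ such that at all points of $X_0\setminus A$ near $q$, the two cones of tangent vectors
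\begin{equation}
\label{e:cones}
|d\log I_j|\leq2\rho_0\,|d\log z_j|,\qquad j=2,3,
\end{equation}
meet only in $0$. Otherwise, a limit of unit vectors would give a nonzero vector at $q$ that is tangent to $A$ and is annihilated by $d\log(I_2/I_3)$.

\smallskip
\noindent
\emph{Step 2: Charts in $X_0$.} Take small numbers $\rho,r>0$, with $\rho<\min\{\rho_0,1/2\}$, and a small $I_0\in\C^*$. To each component and each node of $F_j$ we assign a number $L$ and a chart $\phi:\cyl(-5,\Re L+5)\times\Delta\to X_0$, as follows.
\begin{align*}
\text{Component:}\quad& z=\mu re^\theta, & I&=I_0(1+\rho J), & L&=-\log(\mu\nu r^2).\\
\text{Node:}\quad& x=re^{-\theta}, & xy&=I_0(1+\rho J), & L&=\log(r^2/I_0).
\end{align*}
This gives a cyclic sequence of eight charts for each $j$. We begin it with the chart of $C_1$, which does not depend on $j$, and call it the $j$th \emph{circuit}.

If $r$ is small, and $I_0$ is small depending on $r$, then $\Re L\geq2$ and each chart is an embedding of a neighbourhood of the closure of its domain. Moreover, the closures of the images miss $P_0$. Indeed, a node chart lies within distance $O(r)$ of the node and misses the node. The chart of a component $C$ misses $C$ and approaches $C$ as $I_0\to0$.

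Let $\phi'$ be the chart that follows $\phi$. Put $S(\theta,J)=(\theta+L,J)$ and $T=\phi'^{-1}\circ\phi\circ S$. For a component chart, $\phi\circ S$ is given by $1/z=\nu re^{-\theta}$, and for a node chart by $y=re^\theta(1+\rho J)$. So \eqref{e:z} and \eqref{e:I} show that $T$ is defined near $\bar O$, and that there
\[ T(\theta,J)=\big(\theta+O(\rho+r)+o(1),\ J+O(r/\rho)+o(1)\big). \]
Here the constants in the $O$-terms do not depend on $\rho$, $r$, and $I_0$, and $o(1)$ tends to $0$ uniformly as $I_0\to0$ with $\rho$ and $r$ fixed. In a node chart, $dx\wedge dy=d(xy)\wedge d\theta$. So on the whole domain of each chart,
\[ \phi^*\omega_0=\rho I_0\,(1+O(r)+o(1))\,dJ\wedge d\theta. \]

Fix $\eta\leq\eta_0$ with $M\eta\leq10^{-3}$, where $\eta_0$ and $M$ are as in Theorem \ref{t:chain}, and let $\eta'=\eta/100$. Choose first $\rho$ and then $r$, so that for all sufficiently small $I_0$, the error terms in the last two displays are smaller than $\eta'/2$. We also take $r$ so small that the point $q$ corresponds to a value of $\theta$ with $2<\Re\theta<\Re L-2$ in the charts of $A$. From now on, $\rho$ and $r$ are fixed.

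\smallskip
\noindent
\emph{Step 3: Charts in $X_t$ and their periods.} Fix a sufficiently small $I_0$. Extend each of the finitely many charts $\phi$, on a neighbourhood of the closure of its domain, to a holomorphic family $\phi^t$ of maps to $X_t$. For small $t$, these are embeddings, the transition maps $T^t$ are defined on $O$ with $|T^t-\id|\leq\eta'$, and
\[ (\phi^t)^*\omega_t=\rho I_0(1+h)\,dJ\wedge d\theta,\qquad|h|\leq\eta'. \]
For large $n$, the charts $\phi^{t_n}$ take their values in $Y_n$. On each chart, let $g=\int_0^Jh\,dJ$ and $\lambda=(J+g)\,d\theta$. Then $|g|\leq\eta'$ and $\rho I_0\,d\lambda=(\phi^t)^*\omega_t$. So for consecutive charts, $(T^t)^*\lambda'-S^*\lambda$ is closed. Its period $c$, defined as in Definition \ref{d:chain}, satisfies $|c|\leq5\eta'$ by the Cauchy estimates.

Let $\beta_j(t)$ be the sum of the periods of the eight transitions in the $j$th circuit, the last of which leads back to the chart of $C_1$. We claim that
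\begin{equation}
\label{e:beta}
\beta_j(t)=-\frac1{2\pi i\rho I_0}\int_{F_j}\omega_t.
\end{equation}
In the domain of each chart, join the image of $\gamma$ by the preceding transition map to the circle $S(\gamma)$ by a cylinder that follows $\{J=0\}$ except near its first end. The images of the eight cylinders form a torus in $X_t$. By Stokes' theorem, the integral of $\omega_t$ over the torus is $-2\pi i\rho I_0\beta_j(t)$. For $t=0$, as $r$ and $I_0$ are small, the torus lies in a regular neighbourhood of $F_j$. It meets a disc transverse to any one of the four components, at a general point, once and positively. It is therefore homologous to $F_j$, and the same holds for small $t$. This proves \eqref{e:beta}.

\smallskip
\noindent
\emph{Step 4: The choice of a path.} Let $t=t_n$. Since $t$ is balanced, there are $\alpha_2,\alpha_3,\alpha_4\geq0$ with $\sum\alpha_j=1$ and $\sum\alpha_j\beta_j(t)=0$. For each $m\in\Z$, form a block of at most three circuits, in which the $j$th circuit occurs $\lfloor(m+1)\alpha_j\rfloor-\lfloor m\alpha_j\rfloor$ times. Concatenate the blocks. In any $N$ consecutive blocks, the number of $j$th circuits differs from $N\alpha_j$ by less than 1. So the sum of the periods over these blocks has modulus at most $3\max|\beta_j(t)|$.

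Given $i\in\{2,3\}$, insert one extra copy of the $i$th circuit. Index the resulting doubly infinite sequence of charts so that $\phi_0$ is the chart of $A$ in this copy. Any sum of consecutive periods has modulus at most $70\eta'+10\max|\beta_j(t)|$, allowing for incomplete circuits and blocks at both ends. By \eqref{e:beta}, $\beta_j(t_n)\to0$. Hence, for all large $n$, we have an $\eta$-chain in $Y_n$.

\smallskip
\noindent
\emph{Step 5: Two strips.} Let $x_0\in X_0\setminus A$ be close to $q$. For $i=2,3$, carry out Steps 3 and 4 with $I_0=I_i(x_0)$. Then $x_0=\phi_0^0(\theta_0,0)$ with $1<\Re\theta_0<\ell_0-1$. For large $n$, Theorem \ref{t:chain} gives a holomorphic map $s:\cyl\times\Delta_{1/4}\to Y_n$, which equals $\phi_0^{t_n}\circ(\id+v)$ on the bidisc of radius $1/4$ about $(\theta_0,0)$, with $|v|\leq10^{-3}$. By the Cauchy estimates, $\id+v$ maps the concentric bidisc of radius $1/8$ biholomorphically onto a set containing the bidisc of radius $1/16$, and it takes $\partial/\partial\theta$ into the cone $|dJ|\leq|d\theta|$.

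Composing with $\C\to\cyl$, we conclude that $x_0$ has a neighbourhood $V$ in $X$ with the following property. For large $n$ and $i=2,3$, every point of $V\cap X_{t_n}$ lies on a strip in $Y_n$ whose direction satisfies $|dJ|\leq|d\theta|$ in the chart of $A$ of the $i$th circuit. At $x_0$, these two cones are contained in the cones \eqref{e:cones}, so they meet only in $0$. By continuity, the same holds throughout $V$ if $V$ is small enough. The two strips thus have independent directions, so $x_0\in\Gamma$.

We have shown that $\Gamma$ contains all points of $X_0\setminus A$ near $q$. Applying Lemma \ref{l:spread}(a) to a small disc through $q$ transverse to $A$, we get $q\in\Gamma$. By Lemma \ref{l:spread}(b), $\Gamma=X_0$.
\end{proof}

\section{Punctured K3 surfaces}

\begin{theorem}
\label{t:K3}
The complement of a finite set in a K3 surface is Oka.
\end{theorem}

For the standard facts about K3 surfaces and lattices used below, see \cite{Huybrechts}. Let $\Lambda$ be the K3 lattice. We view the period domain as the space of oriented positive 2-planes in $\Lambda_\R$. The period map is surjective, and it is locally biholomorphic on Kuranishi spaces. By the Torelli theorem, marked K3 surfaces whose periods lie in the same $O(\Lambda)$-orbit are isomorphic.

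We need Verbitsky's description of orbit closures, a consequence of Ratner's theorem (\cite{Verbitsky}; see also \cite{Amerik-Verbitsky}). If a plane $\Pi$ in the period domain contains no nonzero rational vector, then its $O(\Lambda)$-orbit is dense. If $\Pi\cap\Lambda_\Q=\Q v\neq0$, then the closure of its orbit contains every oriented positive plane through $v$.

\begin{lemma}
\label{l:model}
For every integer $d\geq1$, there is a marked K3 surface $X_0$ with six smooth rational curves satisfying $(*)$, whose period plane contains a primitive vector $v\in\Lambda$ with $v^2=2d$. The classes of the six curves span a nondegenerate subspace $N_\R$ of $\Lambda_\R$ of dimension $6$.
\end{lemma}

\begin{proof}
The quartic surface
\[ X_1=\{x_0y_0(x_0^2+y_0^2)+x_1y_1(x_1^2+y_1^2)=0\}\subset\PP^3 \]
is smooth. It contains the skew lines $A=\{y_0=y_1=0\}$ and $A'=\{x_0=x_1=0\}$. It also contains the eight mutually disjoint lines $\{x_1=\zeta x_0,\ y_1=-\zeta^{-3}y_0\}$, $\zeta^8=1$, each of which meets both $A$ and $A'$. Let $C_1,\ldots,C_4$ be four of them. Mark $X_1$, and let $N\subset\Lambda$ be the smallest primitive sublattice containing the classes of the six lines. Their intersection matrix has eigenvalues $-2\pm2\sqrt2$ and $-2$, the last with multiplicity 4. So $N$ has signature $(1,5)$.

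The divisor $h=3(A+A')+2\sum C_i$ has intersection number 2 with each of the six lines. So it is nef on $X_1$, and $h^2>0$. No $\delta\in N$ with $\delta^2=-2$ is orthogonal to $h$. Otherwise $\delta$ or $-\delta$ would be represented on $X_1$ by an effective divisor disjoint from the six lines, and $\delta$ would be orthogonal to $N$.

The lattice $N^\perp$ has signature $(2,14)$, and its discriminant group has at most 6 generators. By a theorem of Nikulin, it has a hyperbolic plane as a direct summand (\cite{Huybrechts}, Ch.\ 14). So it contains a primitive vector $v$ with $v^2=2d$. Choose a positive vector $w\in N^\perp_\R\cap v^\perp$ that is orthogonal to no nonzero rational vector in this space. Let $X_0$ be a marked K3 surface with period spanned by $v$ and $w$. Its N\'eron--Severi lattice is $N$. Changing the marking by a sign and by reflections in $(-2)$-vectors of $N$ does not affect the period. So we may assume that $h$ is nef on $X_0$. Being orthogonal to no $(-2)$-vector of $N$, it is then ample.

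The class $\delta$ of each of the six lines has $\delta^2=-2$ and $h\cdot\delta>0$, so it is effective on $X_0$. Write $\delta=\delta_1+\cdots+\delta_m$, where the $\delta_i\in N$ are classes of irreducible curves on $X_0$. Then $\delta_i^2\geq-2$ and $h\cdot\delta_i>0$. By Riemann--Roch, and since $h$ is nef on $X_1$, each $\delta_i$ is effective on $X_1$ as well. A line has degree 1, so $m=1$. Thus the six classes are represented on $X_0$ by smooth rational curves, and these satisfy $(*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:K3}]
Let $S$ be a marked K3 surface with period $\Pi$, and let $P\subset S$ be finite. If $\Pi$ is rational, then $S$ has Picard number 20. It therefore has an elliptic fibration over $\PP^1$ without multiple fibres, and Proposition \ref{p:fibred} applies.

Otherwise, $\Pi\cap\Lambda$ has rank at most 1. If the rank is 1, let $2d$ be the square of a generator, and if not, let $d=1$. Take $X_0$ and $v$ as in Lemma \ref{l:model}, and let $v,w$ be an oriented orthogonal basis of the period plane of $X_0$. Let $X\to B$ be the Kuranishi family of $X_0$, and identify $B$ with an open subset of the period domain. A plane in $B$ is balanced if and only if it is orthogonal to a convex combination of $F_2,F_3,F_4$. These three classes are linearly independent in $N_\R$ and orthogonal to $v$ and $w$. We claim that the orbit of $\Pi$ contains balanced points arbitrarily close to $0$.

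Suppose that $\Pi\cap\Lambda=0$. Choose $n_1,n_2\in N_\R$ such that the triangle with vertices $(n_1\cdot F_j,\,n_2\cdot F_j)$, $j=2,3,4$, contains the origin of $\R^2$ in its interior. For small $\epsilon>0$, the plane spanned by $v+\epsilon n_1$ and $w+\epsilon n_2$ is close to $0\in B$, and all planes near it are balanced. Since the orbit is dense, the claim follows.

Suppose that $\Pi\cap\Lambda$ has rank 1. Primitive vectors of $\Lambda$ with the same square are $O(\Lambda)$-equivalent, so we may assume that $\Pi\cap\Lambda=\Z v$. Choose $n_1\in N_\R$ with $n_1\cdot F_2>0>n_1\cdot F_3$. For small $\epsilon>0$, take $w'\in v^\perp$ close to $w+\epsilon n_1$, not proportional to a rational vector, with $w'\cdot F_2>0>w'\cdot F_3$. The plane $\Pi'$ spanned by $v$ and $w'$ is close to $0\in B$ and has $\Pi'\cap\Lambda=\Z v$. Every plane through $v$ that is near $\Pi'$ is balanced. By Verbitsky's theorem, there are $g_m\in O(\Lambda)$ with $g_m\Pi\to\Pi'$. The vectors $g_mv\in g_m\Pi$ have square $2d$, so they are bounded, and a subsequence of them is constant. Its value lies in $\Pi'\cap\Lambda$, so it is $\pm v$. Along this subsequence, $g_m\Pi$ contains $v$ and is therefore eventually balanced. This proves the claim.

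We thus have balanced points $t_n\to0$ and isomorphisms $S\to X_{t_n}$. Let $P_n$ be the image of $P$. By Theorem \ref{t:balanced}, $S\setminus P\cong X_{t_n}\setminus P_n$ is Oka.
\end{proof}

\section{The classification}

\noindent
We refer to \cite{BHPV} for the Enriques--Kodaira classification. A compact surface is of class VII if it has first Betti number 1 and Kodaira dimension $\kappa=-\infty$. We count parabolic Inoue surfaces among the Enoki surfaces.

\begin{theorem}
\label{t:main}
For a compact complex surface $S$, the following are equivalent.
\begin{enumerate}
\item[(i)] $S$ is Oka.
\item[(ii)] $S\setminus P$ is Oka for every finite set $P\subset S$.
\item[(iii)] $S$ is dominable by $\C^2$.
\item[(iv)] Some, or equivalently every, minimal model of $S$ is a rational surface, a ruled surface over an elliptic curve, a Hopf surface, an Enoki surface, a surface with $\kappa=0$, or an elliptic surface with $\kappa=1$ whose base orbifold is not hyperbolic.
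\end{enumerate}
\end{theorem}

\begin{corollary}
\label{c:bimeromorphic}
The Oka property is a bimeromorphic invariant of compact complex surfaces.
\end{corollary}

\begin{proof}
Bimeromorphic surfaces have a common iterated blow-up. Condition (ii) passes to a blow-up by Lemma \ref{l:permanence}, and (iii) passes to a blow-down.
\end{proof}

\begin{corollary}
\label{c:group}
A compact surface that is not of class VII is Oka if and only if $\kappa<2$ and its fundamental group is virtually nilpotent. A compact K\"ahler surface is Oka if and only if $\kappa<2$ and its fundamental group is virtually abelian, that is, if and only if it is special.
\end{corollary}

\begin{proof}
We may assume that the surface is minimal. Rational surfaces are simply connected, and a ruled surface has the fundamental group of its base. Surfaces with $\kappa=0$ have virtually abelian fundamental groups, except for Kodaira surfaces, which are not K\"ahler and whose groups are virtually nilpotent.

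Let $\kappa=1$. The fundamental group maps onto that of the base orbifold, which contains a nonabelian free group if the orbifold is hyperbolic. If it is not hyperbolic, then the canonical bundle formula gives $\chi(\mathscr O)>0$. The two groups are then isomorphic (\cite{Friedman-Morgan}, Ch.\ II) and virtually abelian.

The description of special K\"ahler surfaces is due to Campana (\cite{Campana}, \S3).
\end{proof}

Before proving Theorem \ref{t:main}, we recall what we need about minimal surfaces of class VII. Those with $b_2=0$ are Hopf surfaces or Inoue surfaces \cite{Teleman}, and the latter are covered by $\Delta\times\C$. By \cite{OpenAI-GSS}, those with $b_2>0$ contain a global spherical shell. They are therefore Enoki, Inoue--Hirzebruch, or intermediate surfaces, with fundamental group $\Z$ (see \cite{Forstneric-Larusson}).

On the universal cover of an Inoue--Hirzebruch or intermediate surface, there is a \emph{Green function} (\cite{Dloussky-Oeljeklaus}; see also \cite{Brunella}). This is a negative plurisubharmonic function $u$, pluriharmonic outside the compact curves, such that $u\circ g=\lambda u$ for a generator $g$ of the covering group. The number $\lambda>1$ is an integer in the intermediate case, and an eigenvalue of a matrix in $\mathrm{GL}_2(\Z)$ in the Inoue--Hirzebruch case. In particular, $\lambda>3/2$.

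\begin{proof}[Proof of Theorem \ref{t:main}]
Clearly, (ii) $\Rightarrow$ (i) $\Rightarrow$ (iii). Let $S_0$ be any minimal model of $S$.

Suppose that $S_0$ is on the list in (iv). By Lemma \ref{l:permanence}, (ii) will follow if $S_0$ is Oka with punctures. Proposition \ref{p:fibred} gives this for Hirzebruch surfaces, for ruled surfaces over an elliptic curve, for the listed surfaces with $\kappa=1$, and for primary Kodaira surfaces, which are elliptic bundles over elliptic curves. For K3 surfaces it is Theorem \ref{t:K3}, and for tori it is \cite{Forstneric-CAP}, Cor.\ 1.5. Every other minimal surface with $\kappa=0$ has a finite unbranched cover that is a torus, a K3 surface, or a primary Kodaira surface.

In the remaining cases, we find a Zariski open subset, possibly in a finite unbranched cover, that is a $\C$-bundle over a curve of genus at most 1, and apply Proposition \ref{p:fibred} and Lemma \ref{l:permanence}. In $\PP^2$, take the complement of a point. In an Enoki surface, take the complement of the cycle of rational curves \cite{Enoki}. A Hopf surface is finitely covered by the quotient of $\C^2\setminus\{0\}$ by a contraction $(z,w)\mapsto(az+cw^m,bw)$. There we take the image of $\{w\neq0\}$, which fibres over $\C^*/\langle b\rangle$.

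Now suppose that $S_0$ is not on the list. We show that every holomorphic map $F:\C^2\to S_0$ has rank less than 2 everywhere, so (iii) fails. If $S_0$ is of general type, this is a theorem of Kobayashi and Ochiai \cite{Kobayashi-Ochiai}. Let $S_0$ be ruled over a curve of genus at least 2, or elliptic over a hyperbolic orbifold. The composition of $F$ with the projection lifts to the orbifold universal cover $\Delta$ of the base, so it is constant. If $S_0$ is an Inoue surface, then $F$ lifts to $\Delta\times\C$. Finally, let $S_0$ be an Inoue--Hirzebruch or intermediate surface. As in \cite{Forstneric-Larusson}, a lifting of $F$ to the universal cover maps into a level set of the Green function, by Liouville's theorem. These level sets have empty interior, since the function is real analytic and nonconstant on a connected dense open set.
\end{proof}

\section{Families of surfaces}

\begin{theorem}
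\label{t:open}
Let $\pi:X\to B$ be a family of compact complex surfaces over a connected base. The set of $t\in B$ for which $X_t$ is Oka is open. If the fibres are not of class VII, then it is empty or all of $B$.
\end{theorem}

For class VII, the set need not be closed \cite{Forstneric-Larusson}.

\begin{proof}
The fundamental group and the Kodaira dimension of the fibres are constant (\cite{BHPV}, Ch.\ VI). So the second statement follows from Corollary \ref{c:group}, and we may assume that all the fibres are of class VII and that $B$ is a ball.

Suppose that $X_0$ is Oka, that $t_n\to0$, and that no $X_{t_n}$ is Oka. By Theorem \ref{t:main}, the fundamental group is virtually cyclic. Inoue surfaces are aspherical, so the minimal model of $X_{t_n}$ is an Inoue--Hirzebruch or intermediate surface, and the fundamental group is $\Z$. Let $\tilde X$ be the universal cover of $X$, and let $g$ generate its covering group. Pulling back Green functions, we get negative plurisubharmonic functions $u_n\not\equiv-\infty$ on $\tilde X_{t_n}$ with $u_n\circ g=\lambda_nu_n$, where $\lambda_n>3/2$ or $\lambda_n<2/3$.

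Fix a product chart for $\tilde X\to B$ at a point of $\tilde X_0$, and a closed ball $K$ in the fibre coordinates. Scale $u_n$ so that its maximum on $K\times\{t_n\}$ is $-1$. Apply the compactness theorem for plurisubharmonic functions in product charts covering the connected manifold $\tilde X_0$. A subsequence of $(u_n)$ then converges in $L^1_{\mathrm{loc}}$ to a plurisubharmonic function $u\leq0$ on $\tilde X_0$, with $u\not\equiv-\infty$ and $u\leq-1$ in the interior of $K$. Since $\tilde X_0$ is Oka, any two of its points lie on an entire curve, so $u$ is a nonzero constant. But then $\lambda_nu_n=u_n\circ g$ converges to the same constant. Hence $\lambda_n\to1$ along the subsequence, which is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Amerik-Verbitsky}
E. Amerik and M. Verbitsky. \emph{Rational curves and MBM classes on hyperk\"ahler manifolds: a survey.} arXiv:2011.08727.

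\bibitem{ADGWX}
S. An, Y.-H. Du, B. Guo, P.-C. Wang, and S.-Y. Xie. \emph{A local approximation characterization of Oka manifolds} (also titled \emph{Local characterizations of Oka manifolds}). arXiv:2610.10475, version of 14 October 2026.

\bibitem{ADGWX2}
S. An, Y.-H. Du, B. Guo, P.-C. Wang, and S.-Y. Xie. \emph{Oka manifolds are ubiquitous.} arXiv:2610.10493.

\bibitem{BHPV}
W. Barth, K. Hulek, C. Peters, and A. Van de Ven. \emph{Compact complex surfaces.} Second edition. Springer, 2004.

\bibitem{Brunella}
M. Brunella. \emph{A characterization of hyperbolic Kato surfaces.} Publ. Mat. \textbf{58} (2014) 251--261.

\bibitem{Buzzard-Lu}
G. Buzzard and S. Lu. \emph{Algebraic surfaces holomorphically dominable by $\C^2$.} Invent. Math. \textbf{139} (2000) 617--659.

\bibitem{Campana}
F. Campana. \emph{Orbifolds, special varieties and classification theory.} Ann. Inst. Fourier \textbf{54} (2004) 499--630.

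\bibitem{Dloussky-Oeljeklaus}
G. Dloussky and K. Oeljeklaus. \emph{Vector fields and foliations on compact surfaces of class $\mathrm{VII}_0$.} Ann. Inst. Fourier \textbf{49} (1999) 1503--1545.

\bibitem{Enoki}
I. Enoki. \emph{Surfaces of class $\mathrm{VII}_0$ with curves.} T\^ohoku Math. J. \textbf{33} (1981) 453--492.

\bibitem{Forstneric-branched}
F. Forstneri\v c. \emph{The Oka principle for multivalued sections of ramified mappings.} Forum Math. \textbf{15} (2003) 309--328.

\bibitem{Forstneric-CAP}
F. Forstneri\v c. \emph{Runge approximation on convex sets implies the Oka property.} Ann. of Math. \textbf{163} (2006) 689--707.

\bibitem{Forstneric-book}
F. Forstneri\v c. \emph{Stein manifolds and holomorphic mappings.} Second edition. Springer, 2017.

\bibitem{Forstneric-Larusson}
F. Forstneri\v c and F. L\'arusson. \emph{Holomorphic flexibility properties of compact complex surfaces.} Int. Math. Res. Not. (2014) 3714--3734.

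\bibitem{Friedman-Morgan}
R. Friedman and J. Morgan. \emph{Smooth four-manifolds and complex surfaces.} Springer, 1994.

\bibitem{Huybrechts}
D. Huybrechts. \emph{Lectures on K3 surfaces.} Cambridge University Press, 2016.

\bibitem{KLV}
L. Kamenova, S. Lu, and M. Verbitsky. \emph{Kobayashi pseudometric on hyperk\"ahler manifolds.} J. London Math. Soc. \textbf{90} (2014) 436--450.

\bibitem{Kobayashi-Ochiai}
S. Kobayashi and T. Ochiai. \emph{Meromorphic mappings onto compact complex spaces of general type.} Invent. Math. \textbf{31} (1975) 7--16.

\bibitem{Larusson}
F. L\'arusson. \emph{Deformations of Oka manifolds.} Math. Z. \textbf{272} (2012) 1051--1058. arXiv:1106.5300.

\bibitem{OpenAI-K3}
OpenAI. \emph{Every complex K3 surface is Oka.} Preprint, 23 September 2026. \texttt{github.com/openai/math}.

\bibitem{OpenAI-GSS}
OpenAI. \emph{Global spherical shells on minimal surfaces of class VII.} Preprint, 24 September 2026. \texttt{github.com/openai/math}.

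\bibitem{Rosay-Rudin}
J.-P. Rosay and W. Rudin. \emph{Holomorphic maps from $\C^n$ to $\C^n$.} Trans. Amer. Math. Soc. \textbf{310} (1988) 47--86.

\bibitem{Teleman}
A. Teleman. \emph{Projectively flat surfaces and Bogomolov's theorem on class $\mathrm{VII}_0$ surfaces.} Internat. J. Math. \textbf{5} (1994) 253--264.

\bibitem{Verbitsky}
M. Verbitsky. \emph{Ergodic complex structures on hyperk\"ahler manifolds: an erratum.} arXiv:1708.05802.

\bibitem{Xie-Zhao}
S.-Y. Xie and S. Zhao. \emph{Periods of Oka K3 surfaces are dense.} arXiv:2608.24392.

\end{thebibliography}

\end{document}
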